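\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks=true,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\cL}{\mathcal L}
\newcommand{\cB}{\mathcal B}
\newcommand{\cN}{\mathcal N}
\newcommand{\cD}{\mathcal D}
\newcommand{\cU}{\mathcal U}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\wh}{\widehat}
\newcommand{\jp}[1]{\langle #1\rangle}
\newcommand{\lap}{\lessapprox}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

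\begin{document}

\title[The sharp threshold for bounded solutions to dissipative SQG]
{The sharp threshold for bounded solutions to the 2D dissipative quasi-geostrophic equations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 35Q86, 35A02, 35A01, 76D03}
\keywords{Surface quasi-geostrophic equations, non-decaying data, global solutions, non-uniqueness, Leray solutions}

\begin{abstract}
We show that the surface quasi-geostrophic equation with diffusion of order $2\alpha$ has a unique global mild solution for all data with bounded temperature and bounded velocity if and only if $\alpha>\frac12$. Ambrose, Aschoff, Cozzi, and Kelliher proved global well-posedness for $\frac12<\alpha\le1$. We extend their theorem to all $\alpha>1$, where there is no maximum principle, and in their range we lower the bound on the velocity from exponential to logarithmic in time. For each $0<\alpha\le\frac12$ we construct a bounded periodic datum, with bounded velocity, which gives rise to a continuum of global solutions of the unforced equation. These solutions are smooth for positive time and satisfy the energy equality. In particular, Leray solutions of the unforced critical equation are not unique, even for bounded data.
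\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

For $\nu>0$ and $\alpha>0$, and with $\Lambda=(-\Delta)^{1/2}$ and $\nabla^\perp=(-\partial_2,\partial_1)$, the dissipative surface quasi-geostrophic system is
\begin{equation}\tag{$SQG$}\label{SQG}
\begin{cases}
\partial_t\theta+u\cdot\nabla\theta+\nu\Lambda^{2\alpha}\theta=0&\text{in }(0,\infty)\times\R^2,\\
u=-\nabla^\perp\Lambda^{-1}\theta&\text{in }(0,\infty)\times\R^2,\\
\theta|_{t=0}=\theta_0&\text{in }\R^2.
\end{cases}
\end{equation}
Its mathematical study goes back to Constantin, Majda, and Tabak \cite{CMT}. The system is called subcritical, critical, or supercritical according as $\alpha>\frac12$, $\alpha=\frac12$, or $\alpha<\frac12$. Global regularity in the critical case, for smooth periodic data or for data in $L^2$, was proved in \cite{KNV,CV}. We ask for which $\alpha$ the system is globally well-posed when the data are only assumed to be bounded.

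Let $K$ be the kernel of $-\nabla^\perp\Lambda^{-1}$. Since $K*\theta$ need not converge for bounded $\theta$, we impose the constitutive law on each homogeneous Littlewood--Paley block. We call a pair $(\theta_0,u_0)\in(L^\infty(\R^2))^3$ \emph{admissible} if
\[
\dv u_0=0\quad\text{and}\quad\dot\Delta_ju_0=(\dot\Delta_jK)*\theta_0\ \text{ for all }j\in\Z.
\]
Write $g_\alpha(t)$ for the kernel of $e^{-\nu t\Lambda^{2\alpha}}$. The following notion of solution is that of \cite{AACK}.

\begin{definition}\label{D:mild}
A pair $(\theta,u)$ is a \emph{mild solution} on a time interval beginning at $0$ if it is bounded on compact subintervals and, with summation over $i=1,2$,
\begin{equation}\label{mild}
\begin{split}
\theta(t)&=g_\alpha(t)*\theta_0-\int_0^t\partial_ig_\alpha(t-s)*(\theta u_i)(s)\,ds,\\
u(t)&=g_\alpha(t)*u_0-\int_0^t(K*\partial_ig_\alpha(t-s))*(\theta u_i)(s)\,ds.
\end{split}
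\end{equation}
\end{definition}

The closest earlier work is that of Ambrose, Aschoff, Cozzi, and Kelliher \cite{AACK}. They prove that for $\alpha>\frac12$ every admissible pair has a unique local mild solution. Their main theorem is that this solution is global when $\frac12<\alpha\le1$. In that range $\|\theta(t)\|_{L^\infty}\le\|\theta_0\|_{L^\infty}$, and they bound $\|u(t)\|_{L^\infty}$ by an exponential in $t$. The restriction $\alpha\le1$ comes from the maximum principle. Our first theorem removes it.

\begin{theorem}\label{T:global}
Let $\alpha>\frac12$. Every admissible pair has a unique mild solution on $[0,\infty)$. If $\alpha\le1$, then moreover
\[
\|u(t)\|_{L^\infty}\le2\|u_0\|_{L^\infty}+C\log(2+t),\qquad C=C(\alpha,\nu,\|\theta_0\|_{L^\infty}).
\]
\end{theorem}
\begin{proof}See Section \ref{S:global}.\end{proof}

Our main result is that the remaining restriction, $\alpha>\frac12$, cannot be relaxed. Let $\T^2=(\R/2\pi\Z)^2$. Put $X_\alpha=C^{1-2\alpha}(\T^2)$ for $\alpha<\frac12$ and $X_{1/2}=L^\infty(\T^2)$; these spaces are critical for the scaling of \eqref{SQG}.

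\begin{theorem}\label{T:nonunique}
Let $0<\alpha\le\frac12$. There is a mean-zero function $\theta_0=\theta_0(x_2)$ on $\T^2$, with $\theta_0$ and $u_0=-\nabla^\perp\Lambda^{-1}\theta_0$ in $X_\alpha$, for which \eqref{SQG} has a continuum of distinct solutions. Each has the following properties.
\begin{enumerate}
\item $\theta$ and $u$ are smooth on $(0,\infty)\times\T^2$ and have mean zero.
\item $\theta,u\in L^\infty(0,\infty;X_\alpha)\cap C([0,\infty);L^2(\T^2))$, and for all $t\ge0$,
\[
\|\theta(t)\|_{L^2}^2+2\nu\int_0^t\|\Lambda^\alpha\theta\|_{L^2}^2\,ds=\|\theta_0\|_{L^2}^2.
\]
\item As functions on $\R^2$, $(\theta,u)$ form a mild solution with admissible data $(\theta_0,u_0)$.
\end{enumerate}
\end{theorem}
\begin{proof}See Section \ref{S:cascade}.\end{proof}

\begin{cor}
Let $\alpha>0$. Every admissible pair has exactly one global mild solution if and only if $\alpha>\frac12$.
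\end{cor}

For $\alpha=\frac12$, solutions with non-decaying data were constructed by Lazar \cite{Lazar} and by Albritton and Bradshaw \cite{AB}. Uniqueness results for small bounded data are in \cite{Marchand,AB}, and \cite{AB} proposed that for large data uniqueness might fail through symmetry breaking. Theorem \ref{T:nonunique} exhibits such a failure, although the broken symmetry is translation in $x_1$ and the mechanism is not the self-similar bifurcation proposed there.

Three other kinds of non-uniqueness are known for \eqref{SQG}. Convex integration gives rough weak solutions outside the Leray class \cite{BSV}. Vishik's instability method gives examples with an external force \cite{CFMS,MS}. Time-dependent Galilean transformations give examples for non-decaying data \cite{AACK2}, but these are excluded by \eqref{mild}. To our knowledge, Theorem \ref{T:nonunique} is the first example of non-uniqueness of Leray solutions without a force. It also shows that Yuzbasioglu's uniqueness theorem for Baire-generic data in $L^2(\T^2)$ \cite{Y} does not extend to all data.

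Our datum is a sum of localized oscillating shear flows at widely separated scales. One solution is its evolution by pure diffusion. Each shear is unstable while it decays, and amplifies a perturbation by a large factor. The quadratic stress of the amplified perturbation leaves a quadrupole at the next larger scale, where the process repeats. A perturbation can therefore arrive from scale zero in finite time.

Non-uniqueness by quadratic transfer from high to low frequencies is due to Coiculescu and Palasek \cite{CP}. Cascades through infinitely many scales have recently been used for the 2D Euler equations \cite{Choi,Coi,HQSZ1} and the 3D Navier--Stokes equations \cite{HQSZ2}. In particular, a chain of unstable structures, each of which excites the next, appears in \cite{Coi}, and a nested-interval choice of the initial trigger appears in \cite{HQSZ1}. We use no results from these papers. Two facts specific to SQG make our cascade work: every quadrupole excites the fastest growing mode (Proposition \ref{P:spectrum}), and the total stress has a definite sign (identity \eqref{stress}).

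The paper is organized as follows. Section \ref{S:ops} contains estimates for the operators in the equation for a perturbation of a shear flow. In Section \ref{S:linear} we define the datum and obtain matching upper and lower bounds for the linearized evolution. We prove Theorem \ref{T:nonunique} in Section \ref{S:cascade} and, independently, Theorem \ref{T:global} in Section \ref{S:global}. The appendix contains the spectral analysis of a sinusoidal shear. Throughout we take $\nu=1$, as the substitution $\theta(t,x)\mapsto\nu\theta(\nu t,x)$ allows.

\section{Estimates for various operators}\label{S:ops}

In Sections \ref{S:ops}--\ref{S:cascade} we fix $\gamma=2\alpha\in(0,1]$. Constants may depend on $\gamma$.

\subsection{Function spaces}
We work on the tori $\T_P^2=(\R/2\pi P\Z)^2$, where $P$ is a positive integer. \emph{All constants are independent of $P$.} We write $f(x)=\int\wh f(\xi)e^{i\xi\cdot x}\,d\xi$, where $\int d\xi$ means $P^{-2}\sum_{\xi\in P^{-1}\Z^2}$; one-dimensional frequency integrals are interpreted in the same way. Set
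\[
(f,g)=\int\wh f\,\overline{\wh g}\,d\xi=\frac1{4\pi^2}\int_{\T_P^2}f\bar g\,dx,\qquad\|f\|_{H^s}=\|\jp\xi^s\wh f\|_{L^2}.
\]
Let $Z_i$ be multiplication by $P(e^{-ix_i/P}-1)$. Then $\wh{Z_if}(\xi)=P(\wh f(\xi+e_i/P)-\wh f(\xi))$, and we denote these difference quotients by $\nabla\wh f$. Our two basic norms are
\[
\|f\|=\|f\|_{H^{-4}},\qquad\|f\|_Y=\|f\|+\|Z_1f\|+\|Z_2f\|.
\]
For $c\in\R^2$, the \emph{quadrupole} $\sigma_c$ is defined by $\wh\sigma_c(0)=0$ and
\[
\wh\sigma_c(\xi)=\frac{c_1\xi_1\xi_2+c_2(\xi_1^2-\xi_2^2)}{|\xi|}.
\]
This symbol is Lipschitz, so $\|\sigma_c\|_Y\le C|c|$.

\subsection{The perturbation equation}
A function $\Theta(t,x_2)$ satisfying $\partial_t\Theta+\Lambda^\gamma\Theta=0$ solves \eqref{SQG} with velocity $(U,0)$, where $U=\partial_2\Lambda^{-1}\Theta$. For mean-zero $\psi$, the function $\Theta+\Lambda\psi$ is a solution if and only if
\begin{equation}\label{pert}
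\partial_t\psi+\Lambda^\gamma\psi=\cL_U\psi+\cN(\psi),
\end{equation}
where
\[
\cL_V\psi=\Lambda^{-1}\partial_1\big((\Lambda V)\psi-V\Lambda\psi\big),\qquad\cN(\psi)=\Lambda^{-1}(\nabla^\perp\psi\cdot\nabla\Lambda\psi).
\]
A time-dependent translation in $x_1$ adds a function of $t$ to $U$.

By a \emph{shear} we mean a real function $V=\sum_{\zeta\in P^{-1}\Z}V_\zeta e^{i\zeta x_2}$. In Fourier variables,
\begin{align}
\wh{\cL_V\psi}(\xi)&=\sum_\zeta V_\zeta m_\zeta(\xi)\wh\psi(\xi-\zeta e_2),&m_\zeta(\xi)&=\frac{i\xi_1}{|\xi|}\big(|\zeta|-|\xi-\zeta e_2|\big),\label{symL}\\
\wh{\cN(\psi)}(\xi)&=\int n(\xi,\eta)\wh\psi(\eta)\wh\psi(\xi-\eta)\,d\eta,&n(\xi,\eta)&=\frac{\eta^\perp\cdot\xi}{2|\xi|}\big(|\eta|-|\xi-\eta|\big).\label{symN}
\end{align}
Both symbols are extended by $0$ at $\xi=0$, and $n$ is invariant under $\eta\mapsto\xi-\eta$. The triangle inequality gives
\begin{equation}\label{mLip}
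|m_\zeta(\xi)|\le|\xi_1|,\qquad|\nabla_{\xi,\zeta}\,m_\zeta(\xi)|\le C.
\end{equation}
In particular,
\begin{equation}\label{strip}
\|\cL_Vf\|_Y\le C\sum_\zeta|V_\zeta|\jp\zeta^4\|f\|_Y\quad\text{if $\wh f$ is supported in }|\xi_1|\le1.
\end{equation}

\subsection{The linearized operator}
Put $\kappa=1-\gamma/2$ and
\[
[V]=|V(0)|+\sum_\zeta|V_\zeta||\zeta|^\kappa\jp\zeta^5.
\]

\begin{lemma}\label{L:basic}
Let $V$ be a shear and write $\cL_V=-V\partial_1+\cB_V$.
\begin{enumerate}
\item[(a)] $\|\cB_Vf\|\le C[V]\|f\|$ and $\re(\cL_Vf,f)_{H^{-4}}\le C[V]\|f\|^2$. The same holds if $\jp\xi^{-4}$ is replaced by a comparable weight $\mu$ with $|\xi_1\partial_2\mu|\le C\mu$.
\item[(b)] $\|Vf\|\le C[V](\|f\|+\|Z_2f\|)$.
\item[(c)] If $f$ has mean zero and $0<\rho\le1$, then
\[
\|[Z_2,\cL_V-\Lambda^\gamma]f\|\le C(1+[V])\big(\rho^{\gamma/4}\|f\|_Y+\rho^{-1}\|f\|\big).
\]
The same bound holds for $Z_1$ with the additional term $C[V]\|Z_2f\|$.
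\item[(d)] $\|(\cL_V-\Lambda^\gamma)\sigma_c\|_Y\le C(1+[V])|c|$.
\end{enumerate}
\end{lemma}

\begin{proof}
A frequency shift by $\zeta e_2$ has norm at most $C\jp\zeta^4$ on $H^{-4}$. The symbol of $\cB_V$ is $i\xi_1|\xi|^{-1}(|\zeta|+|\xi|-|\xi-\zeta e_2|)$. It is bounded by $2\min(|\zeta|,|\xi|)$, and its gradient in $\xi$ is bounded by $C|\zeta|/(|\zeta|+|\xi|)$. The operator $V\partial_1$ is skew on $L^2$, and conjugating by $\mu$ changes its symbol by
\[
|\xi_1|\,\big|\mu(\xi)/\mu(\xi-\zeta e_2)-1\big|\le C|\zeta|\jp\zeta^4.
\]
This proves (a). For (b), write $V=V(0)+\sum V_\zeta(e^{i\zeta x_2}-1)$, and express $(e^{i\zeta x_2}-1)f$ as a telescoping sum of $P|\zeta|$ frequency shifts of $\pm P^{-1}Z_2f$.

For (c), we have $[Z_2,V\partial_1]=0$ and $[Z_1,V\partial_1]=ie^{-ix_1/P}V$, to which (b) applies. The symbols of $[Z_i,\cB_V]$ and $[Z_i,\Lambda^\gamma]$ are difference quotients of the original symbols. In terms of the input frequency $\eta\ne0$, they are bounded by
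\[
C\min(1,|\zeta|/|\eta|)\le C|\zeta|^\kappa|\eta|^{-\kappa}\quad\text{and}\quad|\eta|^{\gamma-1}\le1+|\eta|^{-\kappa},
\]
respectively. Here we used that $|\zeta|\ge1/P$ if $\zeta\neq0$. It remains to see that
\[
\|\Lambda^{-\kappa}f\|\le C\rho^{\gamma/4}\|f\|_Y+\rho^{-1}\|f\|.
\]
The second term bounds the part $|\eta|>\rho$. On $|\eta|\le\rho$, use H\"older's inequality and $\|\wh f\|_{L^{8/\gamma}(|\eta|\le1)}\le C\|f\|_Y$. The latter is the Sobolev inequality for the piecewise linear interpolant of $\wh f$.

Finally, (d) follows from (c) applied to $\sigma_c$, (a) applied to $\sigma_c$ and $Z_i\sigma_c$, and (b) applied to $\partial_1\sigma_c$ and $\partial_1Z_i\sigma_c$. Indeed, $|\xi_1||\nabla^2\wh\sigma_c|\le C|c|$, and symbols of at most quadratic growth have finite $H^{-4}$ norm.
\end{proof}

The equation $\partial_tf=(\cL_{V(t)}-\Lambda^\gamma)f$ does not couple different values of $\xi_1$. The next lemma transfers bounds for its solution operator $\cU(t,s)$ from $H^{-4}$ to $Y$.

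\begin{lemma}\label{L:transfer}
Let $M,W\ge1$ and $E\subset\R$. Suppose that, on some time interval, $\int(1+[V])\,dt\le W$ and
\[
\|\cU(t,s)f\|\le Me^{\int_s^t\Gamma}\|f\|\qquad(s\le t)
\]
whenever $\wh f$ is supported in $\xi_1\in E\cup(E-1/P)$. Then, for mean-zero $f$ with $\wh f$ supported in $\xi_1\in E$,
\[
\|\cU(t,s)f\|_Y\le C(MW)^Ce^{\int_s^t\Gamma}\|f\|_Y.
\]
\end{lemma}

\begin{proof}
With $Z_0=I$, let $y_i=\sup_te^{-\int_s^t\Gamma}\|Z_i\cU(t,s)f\|$ and $y=y_0+y_1+y_2$. Then $y_0\le M\|f\|$. Duhamel's formula and Lemma \ref{L:basic}(c) give
\[
y_2\le M\|f\|_Y+CMW(\rho^{\gamma/4}y+\rho^{-1}y_0),
\]
and the same bound for $y_1$ with the extra term $CMWy_2$. Hence $y\le C(MW)^2(\rho^{\gamma/4}y+\rho^{-1}M\|f\|_Y)$. Choose $\rho$ so that $C(MW)^2\rho^{\gamma/4}=\frac12$.
\end{proof}

\subsection{Expansions at low frequency}
Let $b\ge2$ be an integer dividing $P$. Define the dilation $\cD$, from functions on $\T_P^2$ to functions on $\T_{P/b}^2$, by $\wh{\cD f}(\xi)=b\wh f(\xi/b)$. Note that $\cD\sigma_c=\sigma_c$. With $\rho=|\xi|+1/b$, a change of variables gives
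\begin{equation}\label{Dnorm}
\|\cD f\|_Y\le Cb^2\|(b\rho)^{-4}\wh f\|_{L^2}+Cb\|(b\rho)^{-4}\nabla\wh f\|_{L^2}.
\end{equation}
Thus $\|\cD f\|_Y\le Cb^2\|f\|_Y$ always, and for $2/b\le r\le1$,
\begin{equation}\label{Dhigh}
\|\cD f\|_Y\le Cb^{-2}r^{-4}\|f\|_Y\quad\text{if }\wh f=0\text{ for }|\xi|<r.
\end{equation}
We now show that, seen from the larger scale, both terms on the right of \eqref{pert} are close to quadrupoles. Let
\[
q(\psi)=\int\frac{(\eta_1^2-\eta_2^2,\,-\eta_1\eta_2)}{2|\eta|}\,|\wh\psi(\eta)|^2\,d\eta\in\R^2.
\]

\begin{lemma}\label{L:low}
\begin{enumerate}
\item[(a)] For real $\psi$ of mean zero,
\[
|q(\psi)|+\|\cN(\psi)\|_Y+b\,\|\cD(\cN(\psi)-\sigma_{q(\psi)})\|_Y\le C\|\psi\|_{H^5}\|\psi\|_Y.
\]
\item[(b)] Let $\Xi$ be a shear with frequencies in $\frac12\le|\zeta|\le2$, let $V=\partial_2\Lambda^{-1}\Xi$, and put $\|V\|_*^2=P\sum|V_\zeta|^2$. If $f$ is real and $\wh f$ is supported in $|\xi_1|\le1$, then
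\[
|(\Xi,f)|+b^{1/2}\big\|\cD\big(\cL_Vf+(\Xi,f)\sigma_{(1,0)}\big)\big\|_Y\le C\|V\|_*\|f\|_Y.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
For $\eta\ne0$ we have the elementary bound
\begin{equation}\label{taylor}
\big|\nabla_\xi\big(|\xi-\eta|-|\eta|+\xi\cdot\eta/|\eta|\big)\big|\le2\min(1,|\xi|/|\eta|).
\end{equation}

(a) Let $n_0=(\eta^\perp\cdot\xi)(\eta\cdot\xi)/(2|\xi||\eta|)$, so that $\wh\sigma_{q(\psi)}=\int n_0|\wh\psi|^2\,d\eta$. Then $|\nabla_\xi n_0|\le C|\eta|$, and by \eqref{taylor},
\[
|n-n_0|\le C|\xi|\min(|\xi|,|\eta|),\qquad|\nabla_\xi(n-n_0)|\le C|\xi|.
\]
Put $\Phi(\xi,\eta)=2\wh\psi(\xi-\eta)/(\jp\eta^4+\jp{\xi-\eta}^4)$. Both $\Phi$ and its difference quotients in $\xi$ are bounded in $L^2_\eta$ by $C\|\psi\|_Y$, uniformly in $\xi$. By the symmetry of $n$, the remainder $R=\cN(\psi)-\sigma_{q(\psi)}$ satisfies
\[
\wh R(\xi)=\int\jp\eta^4\wh\psi(\eta)\Big[(n-n_0)\Phi(\xi,\eta)+n_0\big(\Phi(\xi,\eta)-\Phi(0,\eta)\big)\Big]d\eta.
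\]
Since $1/P\le1/b$, the Cauchy--Schwarz inequality gives $\rho^{-1}|\wh R|+|\nabla\wh R|\le C\rho\|\psi\|_{H^5}\|\psi\|_Y$. Also $|q(\psi)|\le\|\psi\|_{H^5}\|\psi\|$. These two bounds control $\|\cN(\psi)\|_Y$. The bound on $\cD R$ follows from \eqref{Dnorm} and $\|(b\rho)^{-2}\|_{L^2}\le C/b$.

(b) Normalize $\|V\|_*=\|f\|_Y=1$. Let $J=\wh{\Xi f}$, so that $J(0)=(\Xi,f)$, and let
\[
h(\xi_1)^2=\int_{|\xi_2|\le5}\big(|\wh f|^2+|\nabla\wh f|^2\big)\,d\xi_2,\qquad\|h\|_{L^2}\le C.
\]
For $|\xi|\le2$, Cauchy--Schwarz in $\zeta$ gives $|J|+|\nabla J|\le Ch(\xi_1)$. Summing along coordinate lines, we obtain $|J(0)|\le C$ and
\[
|J(\xi)-J(0)|\le C\big(|\xi|h(\xi_1)+|\xi|^{1/2}\big).
\]
By \eqref{taylor}, $m_\zeta=i\sgn(\zeta)\wh\sigma_{(1,0)}+r_\zeta$, where $|r_\zeta|\le C|\xi|^2$ and $|\nabla r_\zeta|\le C|\xi|$. Since $V_\zeta=i\sgn(\zeta)\Xi_\zeta$, the function $R=\cL_Vf+J(0)\sigma_{(1,0)}$ has
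\[
\wh R(\xi)=\sum_\zeta V_\zeta r_\zeta(\xi)\wh f(\xi-\zeta e_2)-\wh\sigma_{(1,0)}(\xi)\big(J(\xi)-J(0)\big).
\]
Hence $\rho^{-1}|\wh R|+|\nabla\wh R|\le C(\rho h(\xi_1)+\rho^{1/2})$ for $|\xi|\le1$. This region contributes at most
\[
C\|(b\rho)^{-2}h(\xi_1)\|_{L^2}+Cb^{1/2}\|(b\rho)^{-5/2}\|_{L^2}\le Cb^{-1/2}
\]
to \eqref{Dnorm}. The region $|\xi|>1$ contributes at most $Cb^{-2}\|R\|_Y\le Cb^{-2}$, by \eqref{strip}.
\end{proof}

\section{Properties of the linearized evolution}\label{S:linear}

\subsection{The sinusoidal shear}
The operator $\cL_{\cos x_2}$ couples only the frequencies $(k,\beta+n)$, $n\in\Z$, where $k\in\R$ and $|\beta|\le\frac12$ are fixed. With $r_n=|(k,\beta+n)|$, it acts on them by
\begin{equation}\label{bloch}
(L_{k,\beta}f)_n=\frac{ik}{2r_n}\big[(1-r_{n-1})f_{n-1}+(1-r_{n+1})f_{n+1}\big],
\end{equation}
with $L_{0,\beta}=0$. We consider $L_{k,\beta}$ on the Hilbert space with norm $\|\jp n^{-4}f_n\|_{\ell^2}$. By \eqref{mLip} it is bounded, and Lipschitz in $(k,\beta)$ in operator norm. Let $\lambda(k,\beta)$ be the largest real part of a point in its spectrum.

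\begin{prop}\label{P:spectrum}
The supremum $\lambda$ of $\lambda(k,\beta)$ is attained at a point $(k_*,\beta_*)$ with $0<k_*<1$ and $|\beta_*|<\frac12$, and the following hold.
\begin{enumerate}
\item[(a)] $\lambda>0.117$, whereas $\lambda(k,\beta)\le\lambda_0:=0.1165$ for $|k|\le0.4$.
\item[(b)] $\lambda$ is an algebraically simple eigenvalue of $L_*=L_{k_*,\beta_*}$, and the rest of the spectrum lies in $\re z\le0$. Its right eigenvector and its left eigenvector $\ell$ decay exponentially in $n$.
\item[(c)] There is $\varphi\in\R$ such that, for $\varphi'\in\varphi+\pi\Z$ and every $c\in\R^2\setminus\{0\}$,
\[
\sum_n\ell_n\,\wh\sigma_c(k_*,\beta_*+n)\,e^{-i(\beta_*+n)\varphi'}\ne0.
\]
\end{enumerate}
\end{prop}
\begin{proof}See Appendix \ref{S:app}.\end{proof}

\subsection{The initial datum}
The construction has one large parameter, $A$. Set
\begin{gather*}
a(t)=Ae^{-t},\qquad G=e^{\lambda A},\qquad b=\lceil G^{1/100}\rceil,\\
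\eps=b^{-\gamma/2},\qquad T=A^3,\qquad t_0=b^{-\gamma}T=\eps^2T.
\end{gather*}
We write $X\lap X'$ if $X\le e^{o(A)}X'$ as $A\to\infty$, uniformly in the times, the functions, and the index $j$ introduced below. Powers of $A$ are absorbed by this notation, whereas $\eps$, $b^{-1}$, and $G^{-1}$ are exponentially small.

For $l\ge1$ let $M_l=\lceil\eps b^l\rceil$ and $\phi_l(y)=(2M_l+1)^{-1}\sum_{|n|\le M_l}e^{iny}$. This function is real, and $|\phi_l|\le\phi_l(0)=1$. The Fourier coefficients of $\phi_l^2$ are nonnegative, have sum $1$, are at most $(\eps b^l)^{-1}$, and vanish beyond frequency $4\eps b^l$. With $\varphi$ from Proposition \ref{P:spectrum}, define
\begin{equation}\label{datum}
\theta_0(x_2)=A\sum_{l\ge1}b^{l(\gamma-1)}\phi_l(x_2)^2\sin(b^lx_2+\varphi+l\pi),\qquad\Theta(t)=e^{-t\Lambda^\gamma}\theta_0.
\end{equation}
The initial velocity is $(U_0,0)$, where $U_0$ is the same series with $\cos$ in place of $\sin$.

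\begin{lemma}\label{L:datum}
The functions $\theta_0$ and $U_0$ belong to $X_\alpha$.
\end{lemma}
\begin{proof}
The $l$th term has frequencies comparable to $b^l$ and is bounded by $Ab^{l(\gamma-1)}$, which settles the case $\gamma<1$. For $\gamma=1$,
\[
(U_0+i\theta_0)(y)=Ae^{i\varphi}\sum_l(-1)^l\phi_l(y)^2e^{ib^ly}.
\]
Let $0<|y|\le\pi$. When $b^l|y|\le1$, use $|\phi_l(y)^2e^{ib^ly}-1|\le2b^l|y|$ and the alternating signs. When $b^l|y|>1$, use $\phi_l(y)^2\le C(\eps b^l|y|)^{-2}$. The partial sums therefore converge, and are bounded uniformly in $y$.
\end{proof}

For $j\ge1$, we call the time interval $[t_j,t_{j-1}]$, where $t_j=b^{-j\gamma}t_0$, \emph{stage $j$}. On it we use the scaling symmetry to write
\begin{equation}\label{scale}
\theta(t,x)=b^{j(\gamma-1)}\theta^{(j)}(b^{j\gamma}t,b^jx).
\end{equation}
In the new variables $P=b^j$ and $t_0\le t\le T$. The shear velocity splits as $U=U^-+U^0+U^+$, corresponding to the terms $l<j$, $l=j$, and $l>j$ of \eqref{datum}. We make a time-dependent translation in $x_1$ so that $U^-(t,0)=0$; the initial value of this translation is at our disposal. Let $\Theta^0$ be the temperature corresponding to $U^0$, and set
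\[
\phi=\phi_j(b^{-j}\,\cdot\,),\qquad L=\cL_{\cos(x_2+\varphi+j\pi)},\qquad V=U-a\phi^2\cos(x_2+\varphi+j\pi).
\]
The $l$th term now has initial amplitude $Ab^{(l-j)(\gamma-1)}$ and frequencies $|\zeta|\in b^{l-j}[1-4\eps,1+4\eps]$. Note that $\gamma-1+\kappa=\gamma/2$, that $t_0b^\gamma=A^3$, and that $|e^{-t|\zeta|^\gamma}-e^{-t}|\le C\eps$ on the frequencies of $U^0$. Summing over $l$, we find on $[t_0,T]$, for large $A$,
\begin{equation}\label{Ubounds}
\begin{gathered}
{}[U^-]+[V]+[U-U^0]+[U-\Lambda^{-\gamma}U^0]\le CA\eps,\qquad[\phi^2-1]\le C\eps^{1/2},\\
\sum_\zeta|U^0_\zeta|\le2a,\qquad\|U^0\|_*\le2a\eps^{-1/2},\qquad\sum_\zeta|U^+_\zeta|\jp\zeta^6\le e^{-A^2}.
\end{gathered}
\end{equation}
In particular $[U]\le C(a+A\eps)$.

\subsection{Upper bounds}
From now on $\cU(t,s)$ is the solution operator of $\partial_tf=(\cL_U-\Lambda^\gamma)f$ in the variables of stage $j$.

We will twice use a standard change of norm. Suppose that $B$ is a bounded operator on a Hilbert space and $\|e^{SB}\|\le e^{\lambda'S}$ for some $S>0$. Then
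\begin{equation}\label{lyap}
N(f)^2=\int_0^Se^{-2\lambda's}\|e^{sB}f\|^2\,ds
\end{equation}
defines an equivalent Hilbert norm, in which $\re(Bf,f)_N\le\lambda'N(f)^2$. Moreover $\|[e^{sB},B']\|\le C\|[B,B']\|$ for $0\le s\le S$ whenever $[B,B']$ is bounded. Consequently $\re(B'f,f)_N\ge-CN(f)^2$ if in addition $B'\ge0$.

\begin{lemma}\label{L:upper}
Let $t_0\le s\le t\le T$ and let $f$ have mean zero.
\begin{enumerate}
\item[(a)] $\|\cU(t,s)f\|\lap e^{\lambda(a(s)-a(t))}\|f\|$, and likewise in $Y$. The same holds for the model equation $\partial_tf=(aL-\Lambda^\gamma)f$.
\item[(b)] If $\wh f$ is supported in $|\xi_1|\le0.4$, then $\|\cU(t,s)f\|\lap e^{\lambda_0A}\|f\|$.
\item[(c)] If $\wh f$ is supported in $|\xi_1|\le2/A$, then $\|\cU(t,s)f\|_Y\lap\|f\|_Y$.
\item[(d)] If $\wh f$ is supported in $|\xi_1|\ge1/A$ and $t\ge T/2$, then $\|\cU(t,s)f\|_Y\lap\|f\|_Y$.
\end{enumerate}
\end{lemma}

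\begin{proof}
By Lemma \ref{L:transfer}, with $W=CAT$, it suffices to obtain bounds in $H^{-4}$; the argument for these does not use the mean-zero condition. Since $\int_{\log A}^T[U]\,dt\le C$, Lemma \ref{L:basic}(a) lets us assume $t\le\log A$ in (a) and (b). Fix $\lambda'>\lambda$.

\smallskip\noindent\textbf{Large $\xi_1$.} On $|\xi_1|\ge k_0\ge1$, use the weight $\mu=|\xi|\mu_0$, where $\mu_0=(\xi_1^2+\xi_2^2/k_0^2)^{-5/2}$. Then $|\xi_1\partial_2\log\mu_0|\le3/k_0$. For $|\zeta|\le2$ and $\eta=\xi-\zeta e_2$, it follows that
\[
m_\zeta(\xi)\frac{\mu(\xi)}{\mu(\eta)}=i\xi_1\Big(\frac{|\zeta|}{|\eta|}-1\Big)\frac{\mu_0(\xi)}{\mu_0(\eta)}=i\xi_1\Big(\frac{|\zeta|}{2|\eta|}+\frac{|\zeta|}{2|\xi|}-1\Big)+O(1/k_0).
\]
The main term gives a skew operator. Treating $U-U^0$ by Lemma \ref{L:basic}(a), we see that the weighted norm grows at a rate at most $Ca/k_0+C(k_0)A\eps$. Fix $k_0$ so that $C/k_0\le\lambda$.

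\smallskip\noindent\textbf{Bounded $\xi_1$.} On $|\xi_1|\le k_0$ we conjugate by $\jp\xi^{-4}$ and work in $L^2$. Let $B$ be the conjugate of $L$. For each $(k,\beta)$, the spectral radius formula gives an integer $S$ with $\|e^{SB}\|<e^{\lambda'S}$ on that fiber. This inequality persists for nearby $(k,\beta)$ and for multiples of $S$. By compactness one $S$ serves for the whole strip, and we use the norm \eqref{lyap}.

The operator $B$ is a sum of two frequency shifts composed with bounded Lipschitz multipliers. Its commutators with $\Lambda^\gamma$, $\phi$, and $V\partial_1$ therefore have norms $O(1)$, $O(\eps)$, and $O(A\eps)$. By \eqref{mLip} and Lemma \ref{L:basic}(a), the conjugate of $\cL_U$ is
\begin{equation}\label{decomp}
a\phi^2B-V\partial_1+O(A\eps).
\end{equation}
Write $f_s=e^{sB}f$. Since $V\partial_1$ is skew and $\Lambda^\gamma\ge0$, a solution satisfies
\[
\frac d{dt}N(f)^2\le a\int_0^Se^{-2\lambda's}\,\partial_s\|\phi f_s\|_{L^2}^2\,ds+CN(f)^2\le(2\lambda'a+C)N(f)^2.
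\]
For the last inequality we integrated by parts, and used $|\phi|\le1$ and
\[
e^{-2\lambda'S}\|\phi f_S\|_{L^2}^2\le\|\phi f\|_{L^2}^2+C\eps\|f\|_{L^2}^2.
\]
Thus $\|\cU(t,s)\|\le CA^Ce^{\lambda'(a(s)-a(t))}$ with $C=C(\lambda')$. Since $\lambda'>\lambda$ is arbitrary, (a) follows. The model equation is the case $\phi=1$, $V=0$. The same argument on $|\xi_1|\le0.4$, with any $\lambda'>\lambda_0$, gives (b).

\smallskip\noindent\textbf{Parts (c) and (d).} On $|\xi_1|\le3/A$, \eqref{mLip} and Lemma \ref{L:basic}(a) bound the growth rate by $Ca/A+CA\eps$, which has bounded integral. On $|\xi_1|\ge1/(2A)$, the rate is at most $\Gamma=C(a+A\eps)-1/(2A)$. For $t\ge T/2$ we have $\int_s^t\Gamma\le C$, as one sees by considering $s\le\log A$ and $s\ge\log A$ separately.
\end{proof}

\subsection{A lower bound}

\begin{lemma}\label{L:lower}
Let $\partial_tf=(aL-\Lambda^\gamma)f$ and $f(t_0)=\sigma_c$. Then
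\[
G|c|\lap\|\one_{|\xi_1|\le1}f(t)\|\qquad\text{for }|t-\tfrac12\log A|\le1.
\]
\end{lemma}

\begin{proof}
Translate in $x_2$ so that $L=\cL_{\cos x_2}$. This multiplies $\wh\sigma_c$ by $e^{-i\xi_2(\varphi+j\pi)}$. Restrict $f$ to a fiber $(k,\beta)$ within a small distance $\delta$ of $(k_*,\beta_*)$. Then
\[
\dot f=aL_*f-Df+O(\delta a)f,\qquad D=\operatorname{diag}(r_n^\gamma)\ge0.
\]
Let $\Pi$ be the spectral projection of $L_*$ at $\lambda$, and let $N$ be the norm \eqref{lyap} for $B=L_*-\lambda\Pi$ and $\lambda'=\lambda/2$. By Proposition \ref{P:spectrum}(b), the operators $D\Pi$, $\Pi D$, and $[B,D]$ are bounded. Put $p=|\sum\ell_nf_n|$ and $p'=N((1-\Pi)f)$. While $a\ge1/\delta$,
\[
\dot p\ge a\big(\lambda p-C\delta(p+p')\big),\qquad\dot p'\le a\big(\tfrac\lambda2p'+C\delta(p+p')\big).
\]
By Proposition \ref{P:spectrum}(c) and continuity, initially $p\ge|c|/C_1$ and $p'\le C_1p$, with $C_1$ independent of $c$ and of small $\delta$. For small $\delta$ the region $p'\le C_1p$ is invariant, and so
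\[
p(t)\ge C_1^{-1}|c|\exp\big((\lambda-C\delta)(a(t_0)-a(t))\big).
\]
At the times in question $a(t)$ is comparable to $A^{1/2}$, so $a(t_0)-a(t)=A-o(A)$. Since $P\ge b$, the lattice points within distance $\delta$ of $(k_*,\beta_*)$ have measure at least $\delta^2$ for large $A$. We sum over these fibers and use that $\delta$ is arbitrary.
\end{proof}

\section{Existence of a continuum of solutions}\label{S:cascade}

\subsection{Passing from one scale to the next}
A real mean-zero function $\psi$ on $\T_P^2$ is a \emph{seed of strength} $c\in\R^2$ if
\[
\|\psi-\sigma_c\|_Y\le\eps^{1/4}|c|,\qquad\|\psi\|_{H^5}\le b^8|c|.
\]
By \eqref{scale}, the final value $\psi(T)$ of stage $j$ becomes $b^{\gamma-5}\cD\psi(T)$ in the variables of stage $j-1$. (For $j=1$, these are the original variables.) We choose the initial translation of each stage to agree with the final translation of the one before. Let
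\[
c_\pm=b^{5-\gamma\pm1}G^{-2}.
\]

\begin{prop}\label{P:step}
The following holds for all large $A$, uniformly in $j\ge1$. Suppose that $\psi(t_0)$ is a seed of strength $c$ on $\T^2_{b^j}$, with $c_-\le|c|\le c_+$. Then the solution of \eqref{pert} exists on $[t_0,T]$ and satisfies $\|\psi\|_{H^5}\le G^{-1/2}$ there. Moreover, $b^{\gamma-5}\cD\psi(T)$ is a seed of strength $\tilde c=b^{\gamma-5}Q(T)$, where
\[
Q(t)=\int_{t_0}^t\big(q(\psi)-(\Theta^0,\psi)\,e_1\big)\,ds,
\]
and
\begin{equation}\label{square}
|\tilde c|=e^{o(A)}\,b^{\gamma-5}G^2|c|^2.
\end{equation}
\end{prop}

\begin{proof}
Let $\omega=G|c|$. The hypothesis on $c$ gives
\begin{equation}\label{omega}
G^{-1}\le\omega\le G^{-0.9},\qquad b^8|c|\le\omega,\qquad|c|\le b^{-3}\omega^2.
\end{equation}

\smallskip\noindent\textbf{Step 1 (Upper bounds).} The function $w=\Lambda\psi$ solves
\[
\partial_tw+(Ue_1-\nabla^\perp\psi)\cdot\nabla w+\Lambda^\gamma w=(\Lambda U)\partial_1\psi.
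\]
This equation is locally well-posed in $H^4$ by the energy method. Put $\mathcal H(\psi)=\|\psi\|_{L^2}^2+\|w\|_{H^4}^2$. While $\|\psi\|_{H^5}\le1$, the $H^4$ estimate for $w$ and the $L^2$ estimate for \eqref{pert} give
\[
\frac d{dt}\mathcal H(\psi)+2\mathcal H(\Lambda^{\gamma/2}\psi)\le C(1+[U])\mathcal H(\psi)\le CA\,\mathcal H(\psi).
\]
The dissipation dominates at frequencies above $(CA)^{1/\gamma}$. Hence
\begin{equation}\label{high}
\|\psi(t)\|_{H^5}\le Ce^{-(t-s)}\|\psi(s)\|_{H^5}+A^C\sup_{[s,t]}\|\psi\|.
\end{equation}

Consider the maximal subinterval starting at $t_0$ on which $\|\psi\|_{H^5}\le G^{-1/2}$, and let $y$ be the supremum there of $e^{-\lambda(A-a(t))}\|\psi(t)\|_Y$. Duhamel's formula and Lemmas \ref{L:upper}(a) and \ref{L:low}(a) give $y\lap|c|+G^{-1/2}y$, so $y\lap|c|$. Using \eqref{high} and \eqref{omega}, we obtain
\begin{equation}\label{up}
\begin{gathered}
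\|\psi(t)\|_Y\lap|c|e^{\lambda(A-a(t))},\qquad\|\psi(t)\|_{H^5}\lap\omega,\\
\|\cN(\psi(t))\|_Y\lap\omega|c|e^{\lambda(A-a(t))}\le\omega^2.
\end{gathered}
\end{equation}
Since $\omega\le G^{-0.9}$, the subinterval is all of $[t_0,T]$.

\smallskip\noindent\textbf{Step 2 (Splitting in $\xi_1$).} Let $\chi$ be a smooth even function, equal to $1$ on $[-1,1]$ and supported in $[-2,2]$. Denote by $f^\flat$ the result of applying the multiplier $\chi(A\xi_1)$ to $f$, and let $f^\sharp=f-f^\flat$. These operations have norm at most $CA$ on $Y$. By Duhamel's formula, \eqref{up}, and Lemma \ref{L:upper}(c),(d),
\begin{equation}\label{split}
\|\psi^\flat\|_Y\lap\omega^2\ \text{ on }[t_0,T],\qquad\|\psi^\sharp\|_Y\lap\omega^2\ \text{ on }[T/2,T].
\end{equation}
Then \eqref{high} with $s=T/2$ gives
\begin{equation}\label{final}
\|\psi(T)\|_{H^5}\lap\omega^2.
\end{equation}
Applying Lemma \ref{L:upper}(b) to the initial value and Lemma \ref{L:upper}(a) to the nonlinear term, we also have
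\begin{equation}\label{long}
\|\one_{|\xi_1|\le0.4}\psi(t)\|\lap e^{-(\lambda-\lambda_0)A}\omega+\omega^2.
\end{equation}

\smallskip\noindent\textbf{Step 3 (The perturbation grows).} Let $f$ be as in Lemma \ref{L:lower}. The difference $\psi-f$ solves the model equation with source $(\cL_U-aL)\psi+\cN(\psi)$. On $|\xi_1|\le1$ we have, as in \eqref{decomp},
\[
\cL_U-aL=a(\phi^2-1)L-V\partial_1+O(A\eps).
\]
By Lemma \ref{L:basic}(b), \eqref{mLip}, and \eqref{Ubounds}, the restriction of $(\cL_U-aL)\psi$ to this strip has norm at most $CA\eps^{1/2}\|\psi\|_Y$. Lemma \ref{L:upper}(a) and \eqref{up} now give
\[
\|\one_{|\xi_1|\le1}(\psi-f)\|\lap(\eps^{1/4}+\eps^{1/2}+\omega)\,\omega.
\]
Therefore Lemma \ref{L:lower} implies
\begin{equation}\label{grow}
\omega\lap\|\psi(t)\|\qquad\text{for }|t-\tfrac12\log A|\le1.
\end{equation}

\smallskip\noindent\textbf{Step 4 (The sign of the stress).} Let $\Xi=\Lambda^{-\gamma}\Theta^0$, so that $\partial_t\Xi=-\Theta^0$. Integration by parts gives
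\begin{align*}
(\Xi,\cL_U\psi)&=0,&(\Xi,\cN(\psi))&=-\big((\Lambda^{-\gamma}U^0)\partial_1\psi,\Lambda\psi\big),\\
(\Lambda\psi,\cN(\psi))&=0,&(\Lambda\psi,\cL_U\psi)&=(U\partial_1\psi,\Lambda\psi).
\end{align*}
Hence $\mathcal E=(\Xi,\psi)+\frac12(\Lambda\psi,\psi)$ satisfies, with $W=U-\Lambda^{-\gamma}U^0$,
\[
\frac{d\mathcal E}{dt}=-2(\Theta^0,\psi)-(\Lambda^{1+\gamma}\psi,\psi)+(W\partial_1\psi,\Lambda\psi).
\]
The last term equals $\frac12([\Lambda,W]\partial_1\psi,\psi)$, so its modulus is at most $C[W]\|\psi\|_{H^1}^2\lap\eps\omega^2$. By Lemma \ref{L:low}(b), $|(\Xi,\psi)|=|(\Xi,\psi^\flat)|\le Ca\eps^{-1/2}\|\psi^\flat\|_Y$. Thus
\[
|\mathcal E(t_0)|\lap\eps^{-1/2}|c|+b^{16}|c|^2,\qquad|\mathcal E(T)|\lap e^{-T}\eps^{-1/2}\omega^2+\omega^4,
\]
and both are $\lap\eps\omega^2$ by \eqref{omega}. Integrating in time and inserting the result in the definition of $Q$, we obtain
\begin{equation}\label{stress}
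Q_1(T)=\frac12\int_{t_0}^T\!\!\int\frac{2\eta_1^2-|\eta|^2+|\eta|^{2+\gamma}}{|\eta|}\,|\wh\psi(t,\eta)|^2\,d\eta\,dt+O\big(e^{o(A)}\eps\omega^2\big).
\end{equation}

Since $\gamma\le1$, we have $r^2-r^{2+\gamma}\le\frac4{27}$ for all $r\ge0$. The symbol in \eqref{stress} is therefore at least $1/(6|\eta|)$ when $|\eta_1|\ge0.4$. It is also at least $-\one_{|\eta|\le1}$ everywhere. Hence the inner integral is bounded below by
\[
\tfrac16\|\psi\|^2-C\|\one_{|\xi_1|\le0.4}\psi\|^2.
\]
By \eqref{grow} and \eqref{long}, $\omega^2\lap Q_1(T)$. Conversely, \eqref{stress} and \eqref{up} give $|Q_1(T)|+|Q_2(T)|\lap\omega^2$. This proves \eqref{square}.

\smallskip\noindent\textbf{Step 5 (The output is a seed).} Since $(\Theta^0,\psi)=(\Theta^0,\psi^\flat)$, we can write
\[
\partial_t\psi^\flat=(\cL_{U^-}-\Lambda^\gamma)\psi^\flat+\partial_t\sigma_{Q(t)}+R,
\]
where
\[
R=\big(\cN(\psi)-\sigma_{q(\psi)}\big)+\big(\cL_{U^0}\psi^\flat+(\Theta^0,\psi^\flat)\sigma_{(1,0)}\big)-\cN(\psi)^\sharp+\cL_{U^+}\psi^\flat.
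\]
We estimate these four terms by Lemma \ref{L:low}(a), Lemma \ref{L:low}(b), \eqref{Dhigh}, and \eqref{strip}, respectively. Using \eqref{Ubounds}, \eqref{up}, \eqref{split}, and $b\ge\eps^{-2}$, we find
\[
\|\cD R\|_Y\lap\big(b^{-1}+(\eps b)^{-1/2}+b^{-2}+b^2e^{-A^2}\big)\omega^2\lap\eps^{1/2}\omega^2.
\]
Lemma \ref{L:low} also gives $|Q(t)|\lap\eps^{-1/2}\omega^2$ for all $t$.

Consider $v=\cD\psi^\flat-\sigma_Q$ as a function of $\tau=b^{-\gamma}t\in[b^{-\gamma}t_0,t_0]$. It satisfies
\[
\partial_\tau v=(\cL_{\tilde U}-\Lambda^\gamma)v+(\cL_{\tilde U}-\Lambda^\gamma)\sigma_Q+b^\gamma\cD R,\qquad\tilde U=b^{\gamma-1}U^-(b^\gamma\tau,b\,\cdot\,).
\]
As in \eqref{Ubounds}, $[\tilde U]\le CA$. The time interval has length at most $t_0=\eps^2A^3$. By Lemmas \ref{L:basic}(a) and \ref{L:transfer}, the solution operator of this equation is therefore bounded on $Y$ by a constant. Duhamel's formula and Lemma \ref{L:basic}(d) give, at the final time,
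\[
\|v\|_Y\lap b^2|c|+t_0\eps^{-1/2}\omega^2+\eps^{1/2}\omega^2\lap\eps^{1/2}\omega^2.
\]
By \eqref{Dhigh} and \eqref{split}, $\|\cD\psi^\sharp(T)\|_Y\lap b^{-2}\omega^2$. Together with \eqref{final}, this yields
\[
\|\cD\psi(T)-\sigma_{Q(T)}\|_Y\lap\eps^{1/2}\omega^2,\qquad\|\cD\psi(T)\|_{H^5}\le b^7\|\psi(T)\|_{H^5}\lap b^7\omega^2.
\]
Since $\omega^2\lap|Q(T)|$, the function $\cD\psi(T)$ is a seed of strength $Q(T)$ for large $A$. Multiplying by $b^{\gamma-5}$ completes the proof.
\end{proof}

\subsection{Passing to the limit}

\begin{proof}[\textbf{Proof of Theorem \ref{T:nonunique}}]
By \eqref{square}, $|c|=c_\pm$ implies $|\tilde c|=e^{o(A)}b^{\pm1}c_\pm$. Fix $A$ so large that Proposition \ref{P:step} holds and
\begin{equation}\label{cover}
|c|=c_-\ \Longrightarrow\ |\tilde c|<c_-,\qquad|c|=c_+\ \Longrightarrow\ |\tilde c|>c_+.
\end{equation}

\smallskip\noindent\textbf{Finite cascades.} Given $J\ge1$ and $s\in I_J=[c_-,c_+]$, start stage $J$ from
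\[
\wh\psi=\chi(|\xi|/b)\,\wh\sigma_{(s,0)}.
\]
Here $\|\psi-\sigma_{(s,0)}\|_Y\le Cb^{-2}s$ and $\|\psi\|_{H^5}\le Cb^7s$, so this is a seed of strength $c^J(s)=(s,0)$.

Suppose that, for $s$ in a closed interval $I_j$, the solution reaches the beginning of stage $j\ge1$ as a seed of strength $c^j(s)$, and that $|c^j|$ maps $I_j$ continuously onto $[c_-,c_+]$. Proposition \ref{P:step} then defines $c^{j-1}$ on $I_j$. It is continuous, by the formula for $Q$ and continuous dependence of $H^4$ solutions on their data. By \eqref{cover} and the intermediate value theorem, $|c^{j-1}|$ maps some closed subinterval $I_{j-1}\subset I_j$ onto $[c_-,c_+]$.

Choose $s\in I_0$. In the original variables we obtain a solution $\Theta+w^J$ of \eqref{SQG} on $[t_J,t_0]$, where $w^J=\Lambda\psi^J$. Up to a translation in $x_1$, the function $\psi^J(t_0)$ is a seed whose strength $c$ satisfies $c_-\le|c|\le c_+$. Since $\wh\sigma_c(1,1)=c_1/\sqrt2$ and $\wh\sigma_c(1,0)=c_2$,
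\begin{equation}\label{nonzero}
|\wh{\psi^J}(t_0,(1,1))|+|\wh{\psi^J}(t_0,(1,0))|\ge\tfrac12c_-.
\end{equation}

\smallskip\noindent\textbf{The limit $J\to\infty$.} On $[t_j,t_{j-1}]$, $j\le J$, we undo the scaling \eqref{scale} in the bound $\|\psi\|_{H^5}\le1$. This gives $\|w^J\|_{H^4}\le C_j$ and
\begin{equation}\label{phys}
\begin{gathered}
\|(w^J,\nabla\psi^J)\|_{L^\infty}\le Cb^{j(\gamma-1)},\qquad\|\nabla(w^J,\nabla\psi^J)\|_{L^\infty}\le Cb^{j\gamma},\\
\|w^J\|_{L^2}\le Cb^{j(\gamma-2)}.
\end{gathered}
\end{equation}
The equation bounds $\partial_tw^J$ in $H^3$ on each stage. A subsequence therefore converges in $C_{\rm loc}((0,t_0];H^3)$ to a function $w$ which satisfies \eqref{nonzero} and \eqref{phys}, and $\theta=\Theta+w$ solves \eqref{SQG} on $(0,t_0]$.

By \eqref{phys} and interpolation, $w$ and its velocity are bounded in $X_\alpha$, and $w(t)\to0$ in $L^2$ as $t\to0$. By Lemma \ref{L:datum}, $\Theta$ and its velocity are also bounded in $X_\alpha$.

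At time $t_0$ we have $\|\theta\|_{H^4}\le Ce^{-A^2}+b^8c_+$, which is as small as we please for large $A$. Mean-zero solutions on $\T^2$ satisfy
\[
\frac d{dt}\|\theta\|_{H^4}^2\le(C\|\theta\|_{H^4}-2)\|\theta\|_{H^4}^2,
\]
so $\theta$ extends to all later times and remains small. It is smooth for $t>0$, because for $m\ge4$ the $H^m$ energy estimate places $\theta$ in $L^2_tH^{m+\gamma/2}$, and this can be iterated. The energy equality holds between positive times, and extends to $t=0$ by continuity in $L^2$.

The identities \eqref{mild} hold with any positive initial time. For fixed $t$, their integrands are bounded in $L^\infty$: for $s\le t/2$ because $\theta u$ is bounded, and for $s\ge t/2$ because it is smooth and periodic. Letting the initial time tend to $0$ gives \eqref{mild}.

Finally, $\theta_0$ does not depend on $x_1$. All the translates $\theta(t,x_1+h,x_2)$, $0\le h<2\pi$, thus have the same data and the same properties. They are pairwise distinct by \eqref{nonzero}.
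\end{proof}

\section{Extending the solution when \texorpdfstring{$\alpha>\frac12$}{alpha>1/2}}\label{S:global}

We use the following local theory from \cite[Theorems 1.2 and 1.6, Sections 3 and 4]{AACK}. For $\alpha>\frac12$, an admissible pair has a unique mild solution on an interval whose length depends only on $\|\theta_0\|_{L^\infty}+\|u_0\|_{L^\infty}$, and the solution is admissible at each time. We also use the standard bounds, for $F(t)$ equal to $\nabla g_\alpha(t)$ or $K*\nabla g_\alpha(t)$,
\begin{equation}\label{kernel}
|F(t,x)|\le C\big(t^{\frac1{2\alpha}}+|x|\big)^{-3},\qquad\|\dot\Delta_jF(t)\|_{L^1}\le C2^je^{-t2^{2\alpha j}/C}.
\end{equation}
By the second bound, the integrals in \eqref{mild} gain any number of derivatives less than $2\alpha-1$. By iteration, the solution is classical for $t>0$, with all spatial derivatives bounded locally in time.

\subsection{Uniformly local energy bounds}
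Weighted energy estimates on large balls are a familiar tool for non-decaying Navier--Stokes flows; see \cite{Zelik,BT}. For $R\ge1$ let
\[
\phi_{R,z}(x)=\jp{(x-z)/R}^{-3/2},\qquad e_R(t)=R^{-2}\sup_z\|\phi_{R,z}\theta(t)\|_{L^2}^2.
\]
We need two bounds on this energy density. The first depends on $u$ but improves as $R\to\infty$. The second is independent of both $u$ and $R$.

\begin{lemma}\label{L:density}
Let $\alpha>1$, and let $(\theta,u)$ be a mild solution on $[0,T^*)$ with admissible data. For $R\ge R_0(\alpha)$ and $0<s\le t<T^*$,
\begin{align}
e_R(t)&\le e_R(s)\exp\Big(\frac CR\int_s^t(1+\|u\|_{L^\infty})\,d\tau\Big),\label{e1}\\
e_R(t)&\le e_R(s)+C\int_s^t(e_R+e_R^2)\,d\tau,\label{e2}
\end{align}
where $C=C(\alpha)$.
\end{lemma}

\begin{proof}
Write $\phi=\phi_{R,z}$. The operator $\phi\Lambda^{2\alpha}\phi^{-1}-\Lambda^{2\alpha}$ has norm at most $C/R$ from $H^\alpha$ to $H^{-\alpha}$. To see this, split the kernel of $\Lambda^{2\alpha}$ into a compactly supported part and a tail bounded by $C\jp{x-y}^{-2-2\alpha}$. For bounded $|x-y|$, the factor $\phi(x)/\phi(y)-1$ and all its derivatives are $O(1/R)$, so the first part gives a pseudodifferential operator of order $2\alpha$ and size $O(1/R)$. For the tail, use $|\phi(x)/\phi(y)-1|\le CR^{-1}\jp{x-y}^{3/2}$ and Young's inequality.

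Let $z=z(t)$ be a $C^1$ curve and put $f=\phi\theta$. Since $\dv u=0$, for $R\ge R_0$ we get
\begin{equation}\label{locen}
\frac d{dt}\|f\|_{L^2}^2+\|\Lambda^\alpha f\|_{L^2}^2\le\frac CR\|f\|_{L^2}^2+\frac CR\int\frac{|u-\dot z|}{\jp{(x-z)/R}}f^2\,dx.
\end{equation}
Taking $z$ constant gives \eqref{e1}.

For \eqref{e2}, let $Q_n$, $n\in\Z^2$, be the square of side $R$ centered at $z+Rn$. Let $z$ solve $\dot z=u_{Q_0}$, the average of $u$ over $Q_0$, with an arbitrary prescribed value at time $t$. By admissibility, $u=K*\theta$ in $BMO$ modulo constants. We apply the $L^2$ boundedness of the Riesz transforms to the part of $\theta$ in $5Q_n$, and the bound $|\nabla K|\le C|x|^{-3}$ to the rest. This gives $\|u-u_{3Q_n}\|_{L^2(3Q_n)}\le CRe_R^{1/2}$. Comparing the averages on neighboring squares,
\[
\|u-\dot z\|_{L^2(Q_n)}\le C\jp nRe_R^{1/2}.
\]
By Ladyzhenskaya's inequality on each square, the last term of \eqref{locen} is at most
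\[
Ce_R^{1/2}\sum_n\|f\|_{L^4(Q_n)}^2\le Ce_R^{1/2}\|f\|_{L^2}\|f\|_{H^1}\le\|\Lambda^\alpha f\|_{L^2}^2+C(1+e_R)\|f\|_{L^2}^2.
\]
Integrating in time and taking the supremum over $z(t)$ gives \eqref{e2}.
\end{proof}

\subsection{Global existence}

\begin{proof}[\textbf{Proof of Theorem \ref{T:global}}]
Let $\alpha>1$, and suppose that the maximal time of existence $T^*$ is finite. Since $\theta(T^*/2)$ is bounded, $e_R(T^*/2)\le e_*$ for some $e_*>0$ independent of $R$. By \eqref{e2} there is $\tau>0$, depending only on $e_*$ and $\alpha$, such that $e_R$ takes time at least $\tau$ to pass from $2e_*$ to $4e_*$.

First fix $s\in(T^*/2,T^*)$ with $s>T^*-\tau$. Since $u$ is bounded on $[0,s]$, we can then use \eqref{e1} to fix $R$ so large that $e_R(s)\le2e_*$. It follows that $e_R\le4e_*$ on $[s,T^*)$. Hence $\theta$ is bounded in $L^2$ of every unit square, uniformly on $[0,T^*)$.

By \eqref{kernel}, the sum over unit squares of the $L^2$ norms of $F(t)$ is at most $Ct^{-1/\alpha}$ for $t\le T^*$. So \eqref{mild} gives
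\[
\|\theta(t)\|_{L^\infty}+\|u(t)\|_{L^\infty}\le C+C\int_0^t(t-t')^{-1/\alpha}\|u(t')\|_{L^\infty}\,dt'\qquad(t<T^*).
\]
Since $1/\alpha<1$, the singular Gr\"onwall inequality bounds the left side on $[0,T^*)$. The local theory then extends the solution beyond $T^*$, a contradiction.

Now let $\frac12<\alpha\le1$. Global existence and the bound $\|\theta(t)\|_{L^\infty}\le\|\theta_0\|_{L^\infty}$ are \cite[Theorems 1.5 and 1.6]{AACK}. To bound the velocity we separate frequencies, in the spirit of the spectral Serfati identity of \cite{AACK2}. Let $W=\sup_{[0,t]}\|u\|_{L^\infty}$ and $v(s)=u(s)-g_\alpha(s)*u_0$. For $s\le t$,
\[
\|\dot\Delta_jv(s)\|_{L^\infty}\le C\min\big(1,\ 2^jtW,\ 2^{j(1-2\alpha)}W\big).
\]
The first bound comes from admissibility, and the other two from \eqref{mild} and \eqref{kernel}. Also $v=\sum_j\dot\Delta_jv$, because by \eqref{mild} the part of $v$ with frequencies below $2^j$ is $O(2^jtW)$. Summing over $j$,
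\[
W\le\|u_0\|_{L^\infty}+C\log\big(2+tW^{\frac{2\alpha}{2\alpha-1}}\big)\le\|u_0\|_{L^\infty}+C'\log(2+t)+\tfrac12W.
\]
This is the stated bound.
\end{proof}

\appendix
\section{The spectrum of the sinusoidal shear}\label{S:app}

We prove Proposition \ref{P:spectrum}. The continued fraction in Step 2 follows the method of Meshalkin and Sinai \cite{MeSi}, which Friedlander and Shvydkoy \cite{FS} used for SQG.

Since $L_{0,\beta}=0$, and $k\mapsto-k$ conjugates the spectrum, we take $k>0$. The operator \eqref{bloch} is a compact perturbation of a bounded skew-adjoint operator, so its spectrum in $\re z>0$ consists of isolated eigenvalues of finite multiplicity. Let $f$ be an eigenvector with eigenvalue $z=ks/2$, where $\re s>0$. With $g_n=1-1/r_n$, the nonzero sequence $d_n=(r_n-1)f_n$ satisfies
\begin{equation}\label{rec}
s\,d_n=-ig_n(d_{n-1}+d_{n+1}).
\end{equation}
The limiting characteristic equation $x+1/x=is$ has one root inside and one outside the unit circle. By Poincar\'e's theorem on linear recurrences, a polynomially bounded solution of \eqref{rec} decays exponentially.

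\smallskip\noindent\textbf{Step 1 (Upper bounds).} Let $v_n=d_n/\sqrt{|g_n|}$, with $v_n=0$ if $g_n=0$ (in which case $d_n=0$). From \eqref{rec},
\begin{equation}\label{bonds}
\re s\sum_n|v_n|^2=\sum_n(\sgn g_n-\sgn g_{n+1})\sqrt{|g_ng_{n+1}|}\,\im(v_{n+1}\bar v_n).
\end{equation}
The set $\{n:r_n\le1\}$ consists of at most two consecutive integers. By \eqref{bonds}, some $g_n$ is negative, and so $k<1$.

If the set has one element, that element is $0$, and $|\beta|<\frac12$. Since $r_1^2+r_{-1}^2=2+2r_0^2$, we have $g_1+g_{-1}\le r_1+r_{-1}-2\le r_0^2$. Then \eqref{bonds} gives
\begin{equation}\label{one}
(\re s)^2\le|g_0|(g_1+g_{-1})\le r_0(1-r_0)\le\tfrac14,\qquad\text{so}\quad\re z\le k/4.
\end{equation}

If the set has two elements, the nonzero terms on the right of \eqref{bonds} involve disjoint pairs of indices. Hence $(\re s)^2\le(1-r)(r'-1)/(rr')$ for two consecutive radii $r<1<r'$. Let $X=r+r'\in(1,3)$ and $p=4rr'$. The triangle with sides $r,r',1$ has height $k$ over the unit side, so Heron's formula gives $4k^2=(X^2-1)(p-X^2+1)$. Also $4(1-r)(r'-1)=4(X-1)-p$. Therefore
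\[
(k\re s)^2\le\frac{X^2-1}4\cdot\frac{(p-X^2+1)(4(X-1)-p)}p\le\frac{X^2-1}4\Big(2\sqrt{X-1}-\sqrt{X^2-1}\Big)^2,
\]
where we maximized over $p>0$. With $y=\sqrt{X+1}\in(\sqrt2,2)$, this reads
\[
4\re z\le F(y):=y(y^2-2)(2-y).
\]
We have $F(\frac74)=\frac{119}{256}$, $F'(\frac74)=-\frac1{16}$, and $F''\le-3$ on $[\sqrt2,2]$. Hence $F\le\frac{119}{256}+\frac1{1536}<0.466$, and $\re z\le0.1165$ in this case. Together with \eqref{one}, this proves the upper bound in (a).

\smallskip\noindent\textbf{Step 2 (A faster mode).} In the one-element case, put $d_n=(-i)^{|n|}h_n$. Then \eqref{rec} becomes the real system
\begin{equation}\label{real}
s\,h_0=|g_0|(h_1+h_{-1}),\qquad s\,h_{\pm n}=g_{\pm n}\big(h_{\pm(n-1)}-h_{\pm(n+1)}\big)\quad(n\ge1).
\end{equation}
Take $(k,\beta)=(0.65,0)$. Then
\[
|g_0|=\tfrac7{13},\quad g_1>0.1615,\quad g_2<0.5245,\quad g_3>0.6742,\quad0.75<g_n<1\ \ (n\ge4).
\]
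For $s>0$, define $\rho_n(s)>0$ by the continued fraction $\rho_n=1/(s/g_n+\rho_{n+1})$. It converges locally uniformly in $s$, because its partial denominators are at least $s$. The sequence $h_0=1$, $h_{\pm n}=\rho_1\cdots\rho_n$ is bounded, since $\rho_n\rho_{n+1}<1$. It solves \eqref{real} provided that $s=2|g_0|\rho_1(s)$.

At $s=0.36$, the number $\bar\rho=\sup_{n\ge4}\rho_n$ satisfies
\[
\bar\rho\Big(0.36+\frac1{0.48+\bar\rho}\Big)\le1.
\]
The left side is increasing in $\bar\rho$ and exceeds $1$ at $\bar\rho=1$, so $\rho_4<1$. Successively,
\[
\rho_3>\frac1{0.534+1}>0.651,\quad\rho_2<\frac1{0.686+0.651}<0.748,\quad\rho_1>\frac1{2.23+0.748}>0.335.
\]
Thus $2|g_0|\rho_1>0.36$. Since $\rho_1\to0$ as $s\to\infty$, there is a root $s>0.36$, and hence an eigenvalue $z>0.117$. This completes (a).

The function $\lambda(k,\beta)$ is upper semicontinuous and is not positive for $|k|\ge1$, so its supremum is attained. By Step 1, a maximizer belongs to the one-element case. We work at such a point $(k,\beta)=(k_*,\beta_*)$ from now on.

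\smallskip\noindent\textbf{Step 3 (Simplicity).} If $d$ and $d'$ solve \eqref{rec} with parameters $s$ and $s'$ in the right half-plane, summation by parts gives
\[
(s+\bar s')\sum_nd_n\bar d_n'/g_n=0.
\]
The form $\sum|d_n|^2/g_n$ therefore vanishes on the span of all such solutions. It is positive definite on $\{d_0=0\}$, so this span is one-dimensional and $d_0\ne0$. Since \eqref{real} has real coefficients, $s$ is real, and we may take $h$ real with $h_0>0$. Multiplying \eqref{real} by $h_{\pm m}/g_{\pm m}$ and summing,
\[
h_{\pm(n-1)}h_{\pm n}=s\sum_{m\ge n}h_{\pm m}^2/g_{\pm m}\qquad(n\ge1).
\]
No tail of $h$ vanishes, since that would force $h_0=0$. Hence $h_n>0$ for all $n$.

By \eqref{bloch} and \eqref{rec}, $\ell_n=r_nd_n$ is a left eigenvector. Using $\sum h_n^2/g_n=0$, we find
\[
\sum_n\ell_nf_n=\sum_n(-1)^nh_n^2/g_n=-2\sum_{n\text{ odd}}h_n^2/g_n\ne0.
\]
The eigenvalue is therefore algebraically simple, which proves (b).

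\smallskip\noindent\textbf{Step 4 (The phase).} Let $D(y)=\sum d_ne^{-i(\beta+n)y}$. The sum in (c) equals
\[
c_1\,ikD'(\varphi')+c_2\,(k^2D+D'')(\varphi').
\]
The two coefficients are linearly independent over $\R$ exactly when $\re\big(\overline{D'}(k^2D+D'')\big)\ne0$ at $\varphi'$. This is the condition $H'(\varphi')\ne0$, where $H=k^2|D|^2+|D'|^2$. The function $H$ is real analytic and $2\pi$-periodic. Its coefficient of $e^{-2iy}$ is
\[
\sum_n(r_n^2-1)\,d_{n+1}\bar d_{n-1}=-\sum_n|r_n^2-1|\,h_{n+1}h_{n-1}<0.
\]
Thus $H$ is not constant, and $H'$ has finitely many zeros in a period. Any $\varphi$ with $H'(\varphi)H'(\varphi+\pi)\ne0$ satisfies (c). \qed

\end{document}
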